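\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Span}{\operatorname{span}}

\title{Isochronous Natural Hamiltonians:\\ Twisted Extensions in $n$ Dimensions\\ and Classification in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all real-analytic potentials in the Euclidean plane whose orbits near an equilibrium are periodic with the same least period. No symmetry, separation of variables or polynomial first integral is assumed. The solutions form three explicit families, each depending on arbitrary functions of one variable: the Cartesian sums, a family which contains the known polar potentials as a special case, and twisted extensions of the harmonic oscillator. The last family exists in every dimension. All these systems are maximally superintegrable with analytic first integrals. For a generic twisted extension, however, every first integral polynomial in the momenta is a polynomial in the Hamiltonian.
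\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 70H06; 70H12; 37J35

\section{Introduction}

The most visible property of a maximally superintegrable Hamiltonian $H=\frac12|p|^2+V(x)$ on $\mathbb E^n$ is that its bounded orbits are closed. The inverse problem, to find the potentials with this property, is older than the theory of superintegrability. Bertrand \cite{Be} solved it for central forces, and Onofri and Pauri \cite{OP} studied it for potentials separable in polar coordinates. Most later work starts instead from first integrals polynomial in the momenta, see \cite{FMSUW,KSV,MPW}. The extension procedure of Chanu, Degiovanni and Rastelli \cite{CDR}, reviewed in \cite{CR}, produces such integrals in arbitrarily high degree for Hamiltonians of the form $\frac12p_u^2+\alpha(u)L+f(u)$, and \cite{CDR} proposes the search for more general procedures of extension. In all these approaches the form of the Hamiltonian or of its integrals is prescribed in advance.

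In this paper we prescribe only the dynamics. We ask for the analytic potentials whose orbits near an equilibrium all have the same least period, as for the isotropic oscillator, and we call them {\it isochronous}. For $n=1$ the answer is classical \cite{Ur,BM}: the graph of $V$ is a parabola whose horizontal chords have been translated. We solve the problem for $n=2$. The result is that {\it an isochronous potential in the plane is either a sum of two one-dimensional ones, or it is obtained from one of two explicit models by moving rigidly the curves of a foliation, opposite leaves undergoing the same Euclidean motion}. One of the two constructions works for every $n$. It is a twisted version of the flat extension of \cite{CDR}, and we prove that in general it has no polynomial first integral except the polynomials in $H$. Hence an analytic potential in Euclidean space can have all its small orbits closed without being separable, or even integrable by polynomials of any degree. To our knowledge the classification is new, and so are the two constructions, apart from their Cartesian and polar special cases.

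Two ideas come from the parallel theory of metrics with closed geodesics. The cancellation between the two halves of an orbit goes back to Zoll \cite{Zo}, and Kiyohara \cite{Ki} used a second-order obstruction to study deformations of round spheres. In that theory closed geodesics are known not to imply polynomial superintegrability \cite{Ma}. Zoll metrics on $\mathbb S^2$ depend on a function of two variables \cite{Gu}. For potentials the orbits must close on all small energy levels at once, and only functions of one variable survive.

\section{Main results}

Functions are real-analytic germs at the origin, unless they are called formal. The even functions $\chi$, $\chi_i$, $\beta$ which occur as parameters vanish at $0$. We write $\Phi^s$ for the flow of $H=\frac12|p|^2+V(x)$.

\begin{definition}
A potential $V$ with $V(0)=0$ and $dV(0)=0$ is {\it isochronous} if all non-constant solutions with initial data near $(0,0)$ are periodic with least period $2\pi$.
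\end{definition}

Any other common period is reduced to $2\pi$ by multiplying $V$ by a constant.

\begin{remark}\label{rem1}
If $\Phi^{2\pi}=\id$ near the origin, the map $\frac1{2\pi}\int_0^{2\pi}d\Phi^{-s}(0)\circ\Phi^s\,ds$ conjugates the flow to its linear part. Therefore $V$ is isochronous if and only if
\[
V=\tfrac12|x|^2+O\big(|x|^3\big)\qquad\text{and}\qquad \Phi^{2\pi}=\id .
\]
The same map carries the integrals of the oscillator to $2n-1$ functionally independent analytic first integrals of $H$.
\end{remark}

Consider a potential $V_0=\frac12|y|^2+O(|y|^3)$, a function $c(y)$ with $c(0)=0$ and $dc(0)\ne0$, and a curve $R_t$ of Euclidean motions with $R_0=\id$ and $R_{-t}=R_t$. The {\it shear} of $V_0$ is the potential
\begin{gather}\label{shear}
V=V_0\circ\Psi^{-1},\qquad \Psi(y)=R_{c(y)}(y)=y+O\big(|y|^2\big).
\end{gather}
We introduce three types of potentials.

\medskip\noindent{\bf Type I.} For an even function $\chi$, define $V_\chi$ on the line by $V_\chi(t+\chi(t))=\frac12t^2$. The potentials of type I are the sums $V_{\chi_1}(x_1)+V_{\chi_2}(x_2)$.

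\medskip\noindent{\bf Type II.} For $\kappa\in\R$ let $S_\kappa$ be the solution of $S''=-\kappa S$, $S(0)=0$, $S'(0)=1$. Put $C_\kappa=S_\kappa'$ and $Q_\kappa(r)=\int_0^rS_\kappa$. Given non-zero constants $a$, $b$, define coordinates $r_1$, $r_2$ by
\[
ay_1=S_\kappa(r_1)+Q_\kappa(r_1),\qquad by_2=S_\kappa(r_2)+Q_\kappa(r_2),
\]
and set
\begin{gather}\label{II}
V_0=\frac{S_\kappa^2(r_1)}{2a^2}+\frac{S_\kappa^2(r_2)}{2b^2},\qquad c=r_1-r_2,\qquad
Z=a(1-\kappa by_2)\,\partial_1-b(1-\kappa ay_1)\,\partial_2 .
\end{gather}
Here $V_0$ is of type I, and $Z$ generates rotations if $\kappa\neq0$ and translations if $\kappa=0$. The potentials of type II are the shears $V^{\kappa,\chi}$ of $V_0$ with $R_t=\exp(\chi(t)Z)$ and $\chi$ even.

\medskip\noindent{\bf Type III.} Let $n\ge1$, let $h(t)$ be an odd function, and let $\beta(t)$ be an even function with values in $\e_1^\perp\subset\R^n$. Put
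\[
\n(t)=\frac{\e_1+\beta(t)}{|\e_1+\beta(t)|},\qquad D(t)=\int_0^th(t')\,\n(t')\,dt' .
\]
The {\it twisted extension} $V_{h,\beta}$ is defined by
\begin{gather}\label{III}
V_{h,\beta}\big(y+D(t)\big)=\tfrac12|y|^2\qquad\text{whenever}\quad \n(t)\cdot y=t .
\end{gather}
It is the shear of $\frac12|y|^2$ in which $c(y)$ solves $\n(c)\cdot y=c$ and $R_t$ is the translation by $D(t)$. For $n=1$ it is $V_\chi$ with $\chi'=h$.

\begin{theorem}\label{T1}
The potentials of types {\rm I} and {\rm II}, and those of type {\rm III} in every dimension, are isochronous.
\end{theorem}

\begin{theorem}\label{T2}
An analytic potential in the plane is isochronous if and only if, after a rotation of the axes, it is of type {\rm I}, {\rm II} or {\rm III}.
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge2$. Assume that the coefficients of $t,t^3,t^5,\dots$ in $h$ and of $t^2,t^4,\dots$ in the components of $\beta$ are algebraically independent over $\mathbb Q$. Then every first integral of $H=\frac12|p|^2+V_{h,\beta}$ which is polynomial in the momenta, with analytic coefficients near the origin, is a polynomial in $H$.
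\end{theorem}

Theorem \ref{T1} follows from Lemmas \ref{Lshear} and \ref{Lmodels}. Theorem \ref{T2} requires four more lemmas, and Theorem \ref{T3} is proved last.

\medskip

Let $V_0$ be isochronous and put $H_0=\frac12|\pi|^2+V_0(y)$, where $\pi$ is the momentum conjugate to $y$. A dot denotes the derivative along the flow of $H_0$. For the data of \eqref{shear} we introduce the Killing fields $Z_t=(dR_t)^{-1}\partial_tR_t$, which are odd in $t$, and the function
\[
\mu(y,\pi)=\pi\cdot Z_{c(y)}(y).
\]
Let $\mathcal U$ be the union of the orbits of $H_0$, of energy $0<E<\varepsilon$, on which $\max c>\frac12|dc(0)|\sqrt E$. After division of $(y,\pi)$ and $c$ by $\sqrt E$, the flow tends to the harmonic one and $c$ tends to $dc(0)$ as $E\to0$, with all derivatives. Hence, for small $\varepsilon$, on each orbit in $\mathcal U$ the function $c$ has exactly two zeros, both simple, and exactly two critical points, both non-degenerate.

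\begin{lemma}\label{Lshear}
Suppose that for every $z\in\mathcal U$ the orbit of $z$ contains a point $z'$ with
\begin{gather}\label{S}
c(z')=-c(z),\qquad \mu(z')=-\mu(z),\qquad \operatorname{sgn}\dot c(z')=\operatorname{sgn}\dot c(z).
\end{gather}
Then the shear $V$ is isochronous.
\end{lemma}

\begin{proof}
We have $d\Psi=dR_c\circ(I+Z_c\otimes dc)$. Therefore the local diffeomorphism
\[
(y,\pi)\mapsto(x,p)=\big(\Psi(y),dR_{c(y)}\pi\big)
\]
pulls $H$ back to $H_0$, and it pulls $p\cdot dx$ back to
\[
\theta=\theta_0+\mu\,dc,\qquad \theta_0=\pi\cdot dy .
\]
The orbits of $H$ thus become the characteristics of $d\theta$ on the levels $\Sigma_E=\{H_0=E\}$.

By \eqref{S}, $\min c=-\max c$ on each orbit of $H_0$ in $\mathcal U$. The Morse lemma with parameters gives a smooth angle $\vartheta$ on $\mathcal U$ with $\dot\vartheta>0$ and $c=(\max c)\cos\vartheta$. The map $\iota\colon z\mapsto z'$ is the reflection of each orbit which changes the sign of $\cos\vartheta$ and preserves $\sin\vartheta$. It is therefore a smooth involution, with fixed set $\{c=0\}$. The restriction of $d\theta_0$ to $\Sigma_E$ is the pull-back of a form on the space of orbits of $H_0$, so $\iota$ preserves it. By \eqref{S}, $\iota$ also preserves $\mu\,dc$. Hence $\iota$ maps characteristics of $d\theta$ to characteristics.

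Take $z_1$ of small energy $E$ with $c=0$, $\dot c>0$, and with $\max c>|dc(0)|\sqrt E$ on its $H_0$-orbit. The rescaled flow of $H$ also tends to the harmonic flow. So the characteristic issuing from $z_1$ is transversal to $\{c=0\}$, and it returns to this set along an arc $\gamma\subset\mathcal U$ close to the corresponding half $\gamma_0$ of the $H_0$-orbit. The characteristic arc $\iota\gamma$ has the same ends as $\gamma$ and lies in $\{c\le0\}$. Consequently the two arcs form a closed orbit, whose action is
\[
\int_\gamma(\theta-\iota^*\theta)=\int_\gamma(\theta_0-\iota^*\theta_0).
\]
The last form is closed on $\Sigma_E\cap\mathcal U$, and its restriction to $\{c=0\}$ vanishes. We may thus replace $\gamma$ by $\gamma_0$, and the action equals that of the $H_0$-orbit of $z_1$.

In a smooth family of periodic orbits, the differential of the action is the period times $dE$. The orbits of $H_0$ have period $2\pi$, hence so do the orbits just found. They fill an open set which accumulates at the origin. By analyticity, $\Phi^{2\pi}=\id$ near the origin.
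\end{proof}

\begin{lemma}\label{Lmodels}
The shears of types {\rm III} and {\rm II} satisfy \eqref{S}.
\end{lemma}

\begin{proof}
For type III write $z=y+i\pi$, so that the orbit of $z$ is $e^{-is}z$. If $c(y)=t$, then $w=\n(t)\cdot z=t+iP$, with $P=\n(t)\cdot\pi$. We have
\[
\dot c=\frac{P}{1-\n'(t)\cdot y},\qquad \mu=h(t)P ,
\]
and so $w\ne0$ on $\mathcal U$. The point $z'=-(\bar w/w)z$ belongs to the same orbit, and $\n(-t)\cdot z'=-t+iP$ because $\n$ is even. Thus $c(z')=-t$, and $P$ is unchanged. Since $h$ is odd, \eqref{S} holds. By Lemma~\ref{Lshear} type III is isochronous. The case $n=1$ shows that type I is isochronous, and in particular so is $V_0$ in \eqref{II}.

For type II put $S_i=S_\kappa(r_i)$, $C_i=C_\kappa(r_i)$, $P_1=a\pi_1$, $P_2=b\pi_2$ and $\omega_i=C_i/(C_i+S_i)$. The equations of motion of $H_0$ are $\dot r_i=P_i/(C_i+S_i)$ and $\dot P_i=-S_iC_i/(C_i+S_i)$. They give
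\[
\dot S_i=\omega_iP_i,\qquad \dot C_i=-\kappa(1-\omega_i)P_i,\qquad \dot P_i=-\omega_iS_i=-(1-\omega_i)C_i .
\]
Along an orbit define $\sigma$, up to a constant, by
\[
\dot\sigma=\omega_1-\omega_2=-S_\kappa(c)/\Delta,\qquad \Delta=(C_1+S_1)(C_2+S_2)>0 .
\]
The functions
\[
\lambda_1=S_2P_1-S_1P_2,\quad \lambda_2=S_1S_2+P_1P_2,\quad \lambda_3=C_2P_1-C_1P_2,\quad \lambda_4=C_1C_2-\kappa P_1P_2
\]
then satisfy
\[
\dot\lambda_1=-\dot\sigma\lambda_2,\qquad \dot\lambda_2=\dot\sigma\lambda_1,\qquad \dot\lambda_3=\dot\sigma\lambda_4,\qquad \dot\lambda_4=\kappa\dot\sigma\lambda_3 .
\]
Moreover, using $1-\kappa(S_\kappa+Q_\kappa)=C_\kappa-\kappa S_\kappa$, we find
\[
\pi\cdot Z=\lambda_3-\kappa\lambda_1,\qquad \dot c=\frac{\lambda_1+\lambda_3}{\Delta},\qquad \frac d{ds}Q_\kappa(c)=-\dot\sigma(\lambda_1+\lambda_3).
\]
It follows that, along the orbit, the $\lambda_j$ and $Q_\kappa(c)$ are single-valued functions of $\sigma$.

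Start from a zero of $c$ and follow the orbit forwards and backwards up to the next zeros. On both arcs $\sigma$ moves monotonically in the same direction, and both arcs end when $\sigma$ reaches the next zero of the function $Q_\kappa(c)$. Hence they cover the same interval of values of $\sigma$. Two points with equal $\sigma$ on the two arcs have opposite $c$, because $Q_\kappa$ is even and increasing for small positive arguments. They have the same $\pi\cdot Z$ and the same sign of $\dot c$. Since $\mu=\chi'(c)\,\pi\cdot Z$ and $\chi'$ is odd, \eqref{S} follows.
\end{proof}

This proves Theorem \ref{T1}. For later use we record how the potentials depend on their parameters. For type III let $h=h_dt^{d-2}+\cdots$, with $h_d\ne0$ and $d\ge3$ odd. For odd $q$, the {\it parameters of level $q$} are the coefficients of $t^{q-1}$ in $\chi$ or $\chi_i$, of $t^{q-2}$ in $h$, and of $t^{q-d}$ in $\beta$. Adding $\epsilon$ to one of them changes $\Psi$ by a map $\delta\Psi$ of order $q-1$. Hence it changes $V$ by $-x\cdot\delta\Psi(x)+O(|x|^{q+1})$. The term of degree $q$ is
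\begin{gather}\label{levels}
\begin{array}{ll}
-\epsilon x_i^q & \text{for } \chi_i \text{ (type I)},\\[3pt]
-\epsilon\,\ell^q,\quad \ell=ax_1-bx_2, & \text{for } \chi \text{ (type II)},\\[3pt]
-\frac{1}{q-1}\,\epsilon\, x_1^q & \text{for } h \text{ (type III)},\\[3pt]
-\frac{q}{q-1}\,\epsilon\, h_d\,x_1^{q-1}x_j & \text{for } \beta_j,\ q>d \text{ (type III)}.
\end{array}
\end{gather}
In the last line both $D$ and $c$ vary, and to lowest order
\[
\delta\Psi=\epsilon h_d\Big(\frac{y_1^{q-1}}{q-1}\,\e_j+y_1^{q-2}y_j\,\e_1\Big).
\]
In particular, every jet of $V$ depends on finitely many parameters. So the three types make sense for formal parameters, and by truncation they satisfy $\Phi^{2\pi}=\id$ formally.

\medskip

From now until the end of the proof of Theorem \ref{T2} we take $n=2$ and write $V=\frac12|x|^2+U$. We call a formal series $U$ of order at least $3$ isochronous if $\Phi^{2\pi}=\id$ formally. The homogeneous part of degree $q$ of $U$ is $U_q$, and the lowest non-zero one is $U_*$. For a function $f(x)$ put $f[s]=f(x\cos s+p\sin s)$ and
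\begin{gather*}
w_1f=\partial_1^2f-\partial_2^2f,\qquad w_2f=\partial_1\partial_2f,\\
\langle f,g\rangle=\iint_{0<\tau<s<2\pi}\sin^2(s-\tau)\big(f[s]g[\tau]-g[s]f[\tau]\big)\,d\tau\,ds .
\end{gather*}
Thus $\langle f,g\rangle$ is a function of $(x,p)$, and it is skew in $f$, $g$. We also use John's operator \cite{Jo}
\[
\Box=\partial_{x_1}\partial_{p_2}-\partial_{x_2}\partial_{p_1}.
\]

\begin{lemma}\label{Lmagnus}
The series $U$ is isochronous if and only if $K(U)=\sum_{r\ge1}K_r(U,\dots,U)$ vanishes, where the $K_r$ are symmetric multilinear maps with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$i)$] $K_r$ sends forms of degrees $q_1,\dots,q_r$ in $x$ to a form of degree $2+\sum(q_i-2)$ in $(x,p)$.
\item[$ii)$] $K_1$ vanishes on forms of odd degree and is injective on forms of even degree.
\item[$iii)$] $\Box K_1=0$ and $\Box K_2(f,g)=\pm\frac14\big(\langle w_1f,w_2g\rangle+\langle w_1g,w_2f\rangle\big)$, with a fixed sign.
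\end{enumerate}
\end{lemma}

\begin{proof}
The harmonic flow has period $2\pi$, so $\Phi^{2\pi}$ is the time $2\pi$ map of the time-dependent Hamiltonian $U[s]$. The Magnus expansion \cite{Mg} writes it formally as the time-one map of a Hamiltonian $K(U)$, whose $r$-th term is an integral of iterated Poisson brackets of $r$ factors $U[s_i]$. This gives $i)$. Since $K(U)$ has order at least $3$, its time-one map is the identity only if $K(U)=0$. The first two terms are
\[
K_1(f)=\int_0^{2\pi}f[s]\,ds,\qquad K_2(f,g)=\pm\frac14\iint_{0<\tau<s<2\pi}\big(\{f[s],g[\tau]\}+\{g[s],f[\tau]\}\big).
\]
For $f$ of odd degree we have $f[s+\pi]=-f[s]$. For $f$ of even degree, $K_1(f)$ restricted to $p=0$ is a positive multiple of $f$. This proves $ii)$. Finally, $\Box f[s]=0$ and
\begin{gather*}
\{f[s],g[\tau]\}=-\sin(s-\tau)\,\nabla f[s]\cdot\nabla g[\tau],\\
\Box\big(f[s]g[\tau]\big)=-\sin(s-\tau)\big(\partial_1f[s]\,\partial_2g[\tau]-\partial_2f[s]\,\partial_1g[\tau]\big).
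\end{gather*}
Hence $\Box\{f[s],g[\tau]\}=\sin^2(s-\tau)\big(w_1f[s]\,w_2g[\tau]-w_2f[s]\,w_1g[\tau]\big)$, and $iii)$ follows.
\end{proof}

The next lemma contains all the rigidity we need.

\begin{lemma}\label{Lpair}
Let $\xi$, $\eta$ be any linear coordinates in the plane, and let $m$, $M$, $m_1$, $m_2$ be odd positive integers.
\begin{enumerate}\itemsep=0pt
\item[$i)$] If $1\le r\le M$, then $\langle\xi^m,\xi^{M-r}\eta^r\rangle\ne0$.
\item[$ii)$] Let $m<m_1$, $m\le m_2$ and $m_2\ge3$. If $\langle\xi^{m_1},g\rangle=\langle\xi^m,g'\rangle$ for forms $g$ and $g'$ of degrees $m_2$ and $m_1+m_2-m$, then $\xi^{m_2-2}$ divides $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute the pairing for functions of $s$ which have only odd harmonics. For odd $j$ let $G$ be the primitive of $e^{-ij\tau}\sin^2\tau$ with zero mean. Then $G(0)=2/\big(ij(j^2-4)\big)$ and
\[
\int_0^{2\pi}\operatorname{sgn}(s-\tau)\sin^2(s-\tau)\,e^{ij\tau}d\tau=2e^{ijs}\big(G(s)-G(0)\big).
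\]
The function $e^{ijs}G(s)$ has only even harmonics. In terms of Fourier coefficients we obtain
\begin{gather}\label{Fourier}
\Big\langle f,\frac{dg}{ds}\Big\rangle=8\pi\sum_{j\ \rm odd}\frac{\hat f_{-j}\,\hat g_j}{4-j^2}.
\end{gather}
Let $J(m,M)=J(M,m)$ be the sum in \eqref{Fourier} for $f=\cos^ms$ and $g=\cos^Ms$, and let $N_k$ be the mean of $\cos^ks$. We need three facts about $J$.

First,
\begin{gather}\label{Jpos}
0<J(m,M)\le\tfrac13N_{m+M}.
\end{gather}
The upper bound holds because the Fourier coefficients are non-negative. For odd $j$ we have $\frac1{4-j^2}=\frac12\int_0^{\pi/2}\sin2\tau\cos j\tau\,d\tau$. Therefore $J=\frac12\int_0^{\pi/2}\Gamma(\tau)\sin2\tau\,d\tau$, where $\Gamma(\tau)$ is the mean of $\cos^ms\cos^M(s+\tau)$. In the binomial expansion of $\cos^M(s+\tau)$ only even powers of $\sin s$ contribute to the mean. So $\Gamma>0$ on $(0,\pi/2)$.

Second, by applying $d^2/ds^2+4$ to $\cos^Ms$ we get, for $M\ge3$,
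\begin{gather}\label{Jrec}
M(M-1)J(m,M-2)=\big(M^2-4\big)J(m,M)+N_{m+M}.
\end{gather}

Third,
\begin{gather}\label{Jmon}
J(m+2,M)\le J(m,M+2)\qquad\text{if}\quad m\le M .
\end{gather}
Indeed, put $J=J(m,M)$ and $N=N_{m+M+2}$. By \eqref{Jrec} and the symmetry of $J$,
\[
J(m,M+2)=J-\psi(M),\qquad J(m+2,M)=J-\psi(m),\qquad \psi(k)=\frac J{k+4}+\frac{N-2J}{k(k+4)} .
\]
Since $N\ge\frac34N_{m+M}>2J$ by \eqref{Jpos}, the function $\psi$ is decreasing, and \eqref{Jmon} follows.

Now evaluate the pairing on the harmonic orbit $\xi=\cos s$, $\eta=u\cos s+v\sin s$. We find
\begin{gather}\label{binom}
\langle\xi^m,\xi^{M-r}\eta^r\rangle=\sum_k\binom rk u^{r-k}v^kI_k(m,M),\qquad I_k(m,M)=\langle\cos^m,\cos^{M-k}\sin^k\rangle .
\end{gather}
By \eqref{Fourier}, $I_1=-8\pi J(m,M)/M\ne0$, which proves $i)$. For $M\ge3$, the identity $\cos^{M-3}\sin^3=\cos^{M-3}\sin-\cos^{M-1}\sin$ and \eqref{Jrec} give
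\begin{gather}\label{ratio}
1+\frac{I_3(m,M)}{I_1(m,M)}=\frac{M\,J(m,M-2)}{(M-2)\,J(m,M)}=\frac{M+2}{M-1}+\frac{N_{m+M}}{(M-1)(M-2)\,J(m,M)} .
\end{gather}

To prove $ii)$, put $M=m_1+m_2-m$ and suppose that $g$ contains $\xi^{m_2-r}\eta^r$ with $r\ge3$. We compare the terms of degree $r$ in $(u,v)$. By \eqref{binom}, the ratio \eqref{ratio} takes the same value at $(m_1,m_2)$ and at $(m,M)$. But $m_2<M$. Moreover $J(m_1,m_2)\le J(m,M)$ by \eqref{Jmon}, because the two pairs have the same sum and $m\le\min(m_1,m_2)$. Hence \eqref{ratio} is strictly larger at $(m_1,m_2)$, a contradiction.
\end{proof}

\begin{lemma}\label{Llead}
Let $U\ne0$ be isochronous and let $f=U_*$ have degree $d$. Then $d$ is odd and, after a rotation, $f=f_1x_1^d+f_2x_2^d$ with $f_1\ne0$. For odd $q>d$, the space $\mathcal N_q$ of the forms $g$ of degree $q$ such that $\langle w_1f,w_2g\rangle=0$ is
\[
\begin{array}{lll}
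{\rm (A)} & \Span\big(x_1^q,\,x_2^q,\,x_1^{q-1}x_2\big) & \text{if } f_2=0,\\[3pt]
{\rm (B)} & \Span\big(x_1^q,\,x_2^q\big) & \text{if } f_2\ne0,\ d\ge5,\\[3pt]
{\rm (C)} & \Span\big(x_1^q,\,x_2^q,\,\ell^q\big) & \text{if } f=-\frac12\big(ax_1^3+bx_2^3\big),\ ab\ne0,\ \ell=ax_1-bx_2 .
\end{array}
\]
\end{lemma}

\begin{proof}
We shall use the following consequence of Lemma \ref{Lpair} $i)$, obtained by looking at the terms of lowest order in $\eta$:
\begin{gather}\label{low}
\text{if $g$, $g'$ are forms of odd degrees, $\eta\nmid g$, $\eta\mid g'$ and $\langle g,g'\rangle=0$, then $g'=0$.}
\end{gather}

The lowest term of $K(U)$ is $K_1(f)$, so $d$ is odd. In degree $2d-2$ we have $K_1(U_{2d-2})+K_2(f,f)=0$, whence $\langle w_1f,w_2f\rangle=0$. If $w_1f\ne0$, choose $\eta$ not dividing it, and subtract from $w_2f$ a multiple of $w_1f$ so that the difference is divisible by $\eta$. By \eqref{low} the difference vanishes. In all cases, then, $w_1f$ and $w_2f$ are linearly dependent. A rotation by an angle $\varphi$ replaces $w_2f$ by $w_2f\cos2\varphi-\frac12w_1f\sin2\varphi$. So we can assume $w_2f=0$, which is the stated form of $f$.

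Put $m=d-2$ and $M=q-2$. In cases (A) and (C), $w_1f$ is a multiple of $\xi^m$, with $\xi=x_1$ and $\xi=\ell$ respectively. Since $\langle\xi^m,\xi^M\rangle=0$ by parity in $s$, \eqref{low} shows that $g\in\mathcal N_q$ if and only if $w_2g$ is a multiple of $\xi^M$. This gives the two spaces.

In case (B), $w_1f$ is a multiple of $f_1x_1^m-f_2x_2^m$, with $m\ge3$. Let $g\in\mathcal N_q$ and $w_2g=\sum g_rx_1^{M-r}x_2^r$. The terms of degree $m$ in $(x_2,p_2)$ give
\[
f_1g_m\langle x_1^m,x_1^{M-m}x_2^m\rangle+f_2g_0\langle x_1^M,x_2^m\rangle=0 .
\]
Lemma \ref{Lpair} $ii)$ with $m_1=M$ and $m_2=m$ yields $g_0=0$. Then $w_2g=0$ by \eqref{low}.
\end{proof}

We fix a complement $\mathcal N_q'$ of $\mathcal N_q$ in the space of forms of degree $q$.

\begin{lemma}\label{Lcomp}
Let $U$ and $f$ be as in Lemma {\rm\ref{Llead}}. Suppose that $U=W+A+B+\delta$, where
\begin{enumerate}\itemsep=0pt
\item[$1)$] $W_*=f$, the series $A$, $B$, $\delta$ have order greater than $d$, and $w_2B=0$;
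\item[$2)$] $W$, $W+A$ and $W+B$ are isochronous;
\item[$3)$] $\delta_q\in\mathcal N_q'$ for every odd $q>d$.
\end{enumerate}
If $A=0$ or $B=0$, then $\delta=0$. Otherwise $A_*$ and $B_*$ have odd degrees $q_1$ and $q_2$, and
\begin{gather}\label{cross}
\langle w_2A_*,w_1B_*\rangle=\langle w_1f,w_2\delta_{q_1+q_2-d}\rangle .
\end{gather}
\end{lemma}

\begin{proof}
If $A\ne0$, the lowest term of $K(W+A)-K(W)=0$ is $K_1(A_*)$, so $A_*$ has odd degree. The same holds for $B$. Put $W'=W+A+B$. By $2)$,
\[
K(W')=K(W')-K(W+A)-K(W+B)+K(W),
\]
and this consists of the multilinear terms which contain both $A$ and $B$. If $AB\neq0$, it is $2K_2(A_*,B_*)$ plus terms of degree greater than $k_0=q_1+q_2-2$. If $AB=0$, it is zero, and we put $k_0=\infty$.

Let $q$ be the least odd degree with $\delta_q\ne0$, or $q=\infty$ if there is none. Put $k=\min(k_0,q+d-2)$. In the equation
\begin{gather}\label{KK}
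0=K(W')+\big(K(W'+\delta)-K(W')\big),
\end{gather}
the bracket is $K_1(\delta)$ plus terms of degree at least $\operatorname{ord}\delta+d-2$. Suppose that the lowest non-zero component of $\delta$ of even degree had degree $k'<k$. Then $K_1(\delta_{k'})$ would be the only term of degree $k'$ in \eqref{KK}, against Lemma \ref{Lmagnus} $ii)$. So $\delta$ has no component of even degree less than $k$. In particular, $k=\infty$ implies $\delta=0$.

For finite $k$, the part of degree $k$ of \eqref{KK} is
\[
K(W')_k+K_1(\delta_k)+2K_2(f,\delta_{k-d+2})=0 .
\]
We apply $\Box$ and use $w_2f=w_2B_*=0$. If $k<k_0$, we get $\langle w_1f,w_2\delta_q\rangle=0$, that is $\delta_q\in\mathcal N_q$. This contradicts $3)$ and $\delta_q\neq0$. Hence $k=k_0$, and if this number is finite we get \eqref{cross}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T2}}]
One direction is Theorem \ref{T1}. Conversely, let $V=\frac12|x|^2+U$ be isochronous. We can assume $U\ne0$, and we treat the three cases of Lemma \ref{Llead}. In each case we choose $W$, $A$, $B$ with formal parameters. Those of level at most $d$ are chosen so that $W_*=f$ and so that $A$, $B$ have order greater than $d$. By \eqref{levels}, the parameters of level $q>d$ do not affect lower degrees, and they change $(W+A+B)_q$ by an arbitrary element of $\mathcal N_q$. They can therefore be chosen recursively so that condition $3)$ of Lemma \ref{Lcomp} holds. Condition $2)$ will follow from Theorem \ref{T1}.

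\smallskip
{\it Case} (A). We take
\[
W=V_{h,0}-\tfrac12|x|^2,\qquad A=V_{h,\beta}-V_{h,0},\qquad B=V_{\chi_2}(x_2)-\tfrac12x_2^2 .
\]
Then $W$ and $W+B$ correspond to type I, and $W+A$ to type III. If $AB\ne0$, then $A_*$ and $B_*$ are multiples of $x_1^{q_1-1}x_2$ and $x_2^{q_2}$, with $q_1,q_2>d$. By \eqref{cross} and Lemma \ref{Lpair} $ii)$ with $\xi=x_1$ and $m=d-2$, the form $x_2^{q_2-2}$ is divisible by $x_1$, which is absurd. So $AB=0$ and $\delta=0$. Thus $V$ is formally of type I or III.

\smallskip
{\it Case} (B). We take $W=V_{\chi_1}(x_1)+V_{\chi_2}(x_2)-\frac12|x|^2$ and $A=B=0$. Then $\delta=0$, and $V$ is formally of type I.

\smallskip
{\it Case} (C). The potential $V^{\kappa,0}$ is of type I, and its first summand corresponds to the even function $\frac12at^2+\frac18\kappa a^3t^4+\cdots$. Given $\chi_1=\frac12at^2+\cdots$ and $\chi_2=\frac12bt^2+\cdots$, we define $\kappa$ by requiring that $\frac18\kappa a^3$ be the coefficient of $t^4$ in $\chi_1$. With $\chi=O(t^4)$ we take
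\[
W=V^{\kappa,0}-\tfrac12|x|^2,\qquad A=V^{\kappa,\chi}-V^{\kappa,0},\qquad B=V_{\chi_1}(x_1)+V_{\chi_2}(x_2)-V^{\kappa,0}.
\]
The number $\kappa$ is fixed at level $5$, and $A_5$ does not depend on it. So the recursive choice is again possible.

Suppose $AB\ne0$. Then $A_*$ is a multiple of $\ell^{q_1}$, and $w_1B_*=b_1x_1^{m_2}+b_2x_2^{m_2}$ with $m_2=q_2-2\ge3$. By \eqref{cross} and Lemma \ref{Lpair} $ii)$ with $\xi=\ell$ and $m=1$, this binomial is divisible by $\ell^{m_2-2}$. If $m_2=3$, then $b_1=0$ by the choice of $\kappa$, and $x_2^3$ is not divisible by $\ell$. If $m_2\ge5$, the binomial either has only simple factors or is a multiple of a power of $x_1$ or $x_2$, so it is not divisible by $\ell^2$. Therefore $AB=0$ and $\delta=0$. Thus $V$ is formally of type I or II.

\smallskip
{\it Convergence.} For type I, the function $t+\chi_i(t)$ is the inverse of an analytic square root of twice the restriction of $V$ to the $i$-th axis, so it converges. For the other types we use a standard consequence of the theorems of Weierstrass and Puiseux: if $G\not\equiv0$ is convergent, any formal series $\phi(\tau)$ with $\phi(0)=0$ and $G(\tau,\phi(\tau))=0$ converges.

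For type II, choose an analytic curve $y(t)$ through the origin with $c(y(t))=t$. Then $\chi(t)$ is a root of
\[
G(t,\chi)=V\big(\exp(\chi Z)y(t)\big)-V_0(y(t)).
\]
Since $Z(0)\ne0$, we have $G(0,\chi)\not\equiv0$. So $\chi$ converges.

For type III, regard $\beta$ as a scalar, and put $\zeta=D(t)+t\n(t)$ and $v=(-\beta,1)$. By \eqref{III}, $V(\zeta+uv)=\frac12\big(t^2+u^2|v|^2\big)$ for all $u$. Hence
\[
dV(\zeta)\,v=0,\qquad d^2U(\zeta)(v,v)=0 .
\]
We use $\tau=\zeta_1=t+\cdots$ as formal parameter. By the implicit function theorem, the first equation gives $\zeta_2=\beta\tau+O(\tau^2)$ as a convergent function of $(\tau,\beta)$. The second equation becomes
\[
G(\tau,\beta)=d(d-1)f_1\beta^2\tau^{d-2}+O\big(\tau^{d-1}\big)=0,
\]
with $G$ convergent and non-zero. So $\beta$ and $\zeta$ converge as series in $\tau$, and so does $t$, because $t^2=2V(\zeta)$. Hence $\beta(t)$, $D(t)$ and $h(t)$ converge.
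\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T3}}]
Let $H_0=\frac12(|x|^2+|p|^2)$. Let $\mathcal P_N$ be the space of forms of degree $N$ in $(x,p)$ whose degree in $p$ is at most $k$. A first integral of $H_0$ is invariant under $(x,p)\mapsto(p,-x)$. Hence $\{H_0,\cdot\}$ is injective on $\mathcal P_N$ for $N>2k$.

Suppose that $F=\sum_{N\ge\nu}F_N$, with $F_N\in\mathcal P_N$ and $F_\nu\neq0$, is a first integral of $H$ which is not a polynomial in $H$. Then $F_\nu$ is a first integral of $H_0$, and $\nu$ is even. If $F_\nu=\lambda H_0^j$, then $2j\le k$, and we subtract $\lambda H^j$ from $F$. After finitely many such steps, $F_\nu$ is not a multiple of a power of $H_0$.

Let $\mathbb F$ be the field generated by the coefficients of the $F_N$ with $N\le2k$. Let $\mathbb F_q$ be its extension by the parameters of level less than $q$; here $d=3$. The coefficients of $V$ are polynomials over $\mathbb Q$ in the parameters. The equations
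\begin{gather}\label{rec}
\{H_0,F_N\}+\sum_{j\ge3}\{V_j,F_{N-j+2}\}=0
\end{gather}
show by induction that $F_N$ is defined over $\mathbb F_q$ for $N<\nu+q-2$. The field $\mathbb F$ has finite transcendence degree. Therefore, for all but finitely many odd $q$, the parameters of level $q$ are algebraically independent over $\mathbb F_q$. Fix such a $q>k+2$, and consider \eqref{rec} for $N=\nu+q-2$. The subspace $\{H_0,\mathcal P_N\}$ is defined over $\mathbb Q$. By \eqref{levels} and the independence of the parameters, it contains $\{g,F_\nu\}$ for each of the forms $g=x_1^{q-1}x_j$, $1\le j\le n$.

If $G$ is odd and its derivative along the harmonic flow is $R$, then $G=-\frac12\int_0^\pi R\,ds$, the integral being taken along that flow. Moreover $\partial_pF_\nu$ evolves as $\cos s\,\partial_pF_\nu-\sin s\,\partial_xF_\nu$. It follows that
\[
\int_0^\pi\nabla g[s]\cdot\big(\cos s\,\partial_pF_\nu-\sin s\,\partial_xF_\nu\big)\,ds
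\]
has degree at most $k$ in $p$. We restrict it to $x_1=0$, where $x_1[s]=p_1\sin s$.

For $j=1$ we obtain a non-zero multiple of $p_1^{q-1}\partial_{x_1}F_\nu$. So $\partial_{x_1}F_\nu=0$ on $x_1=0$. For $j\ge2$, using this fact and $(q-1)\int_0^\pi\sin^{q-2}\cos^2=\int_0^\pi\sin^q$, we obtain a non-zero multiple of
\[
p_1^{q-2}\big(x_j\,\partial_{p_1}F_\nu-p_1\,\partial_{x_j}F_\nu\big).
\]
So the bracket vanishes on $x_1=0$ as well. These relations say that $\{F_\nu,\,p_1p_j+x_1x_j\}=0$ on $x_1=0$, for all $j$. Each of these Poisson brackets is a first integral of $H_0$, and every harmonic orbit meets $x_1=0$. Hence they vanish identically.

The functions $p_1p_j+x_1x_j$ generate the Lie algebra $\mathfrak u(n)$, and the group ${\rm U}(n)$ is transitive on the levels of $H_0$. Therefore $F_\nu$ is a multiple of a power of $H_0$, a contradiction.
\end{proof}

The proof of Theorem \ref{T2} can be turned into a test for a given planar potential $V=\frac12|x|^2+U$.
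\begin{enumerate}\itemsep=0pt
\item Check that $U_*$ has odd degree $d$ and can be rotated into the form $f_1x_1^d+f_2x_2^d$.
\item If $w_2V=0$ in these axes, check that both summands of $V$ are of the form $V_\chi$.
\item Otherwise $V$ can only be of type III, if $f_1f_2=0$, or of type II, if $f_1f_2\ne0$ and $d=3$.
\item Read off the parameters level by level from \eqref{levels}, and compare.
\end{enumerate}

\section{Applications and examples}

\subsection*{Example 1: $\boldsymbol{n=1}$}

The potentials $V_\chi$ are the classical isochronous potentials \cite{Ur,BM}. The summands of \eqref{II} are rescalings of the one with
\[
\chi(t)=\frac{1-\sqrt{1-\kappa t^2}}{\kappa},
\]
a family which occurs in \cite{SS,Do}. For $\kappa=0$, where $\chi=\frac12t^2$, and for $\kappa=-1$ we get respectively
\[
V=1+x-\sqrt{1+2x},\qquad V=\frac18\Big(1+x-\frac1{1+x}\Big)^2 .
\]
Theorem \ref{T2} characterises this family. A planar isochronous potential with cubic term $-\frac12(ax_1^3+bx_2^3)$, $ab\neq0$, can fail to be a Cartesian sum only if it is a shear of a sum of two of its members with the same $\kappa$.

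\subsection*{Example 2: $\boldsymbol{n=2}$}

{\bf The polar case.} In type II take $\kappa=-1$. Then $1+ay_1=e^{r_1}$ and $1+by_2=e^{r_2}$, and $Z$ generates the rotations about $O=(-1/a,-1/b)$. In polar coordinates $(\rho,\varphi)$ centred at $O$,
\[
V_0=\frac{\rho^2}8+\frac1{8\rho^2}\Big(\frac1{a^4\cos^2\varphi}+\frac1{b^4\sin^2\varphi}\Big)+\text{const},
\]
which is a Smorodinsky--Winternitz potential \cite{FMSUW}. The function $c$ depends on $\varphi$ only, so the shear just changes the angular term. We recover separable potentials of the kind considered in \cite{OP}.

\medskip\noindent{\bf The translational case.} In type II take $\kappa=0$ and $a=b=1$. With $u=\frac12(r_1+r_2)$ and $t=r_1-r_2$, the potential is given by
\[
x_1+x_2=2u+u^2+\tfrac14t^2,\qquad x_1-x_2=t(1+u)+2\chi(t),\qquad V=u^2+\tfrac14t^2 .
\]
It is isochronous for every even $\chi$. For $\chi=\epsilon t^4$, $\epsilon\ne0$, it is an algebraic function. Its cubic term is $-\frac12(x_1^3+x_2^3)$, and its quintic term contains $-\epsilon(x_1-x_2)^5$. So it is not of type I in any axes.

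\medskip\noindent{\bf The twisted case.} In type III take $h=t$ and $\beta=\epsilon t^2$. By \eqref{levels},
\[
V=1+x_1-\sqrt{1+2x_1}+\tfrac12x_2^2-\tfrac54\,\epsilon\,x_1^4x_2+O\big(|x|^6\big).
\]
By Lemma \ref{Llead}, for $\epsilon\neq0$ it is neither a Cartesian sum nor a potential of case (C).

\subsection*{Example 3: $\boldsymbol{n\ge3}$}

For type III choose an orthonormal frame $E_2(t),\dots,E_n(t)$ of $\n(t)^\perp$ with $E_j'=-k_j\n$. Use the coordinates $(t,u)$ defined by $x=D(t)+t\n(t)+\sum u_jE_j(t)$. The Hamiltonian becomes
\[
H=\frac{\big(p_t-t\,k(t)\cdot p_u\big)^2}{2\big(1+h(t)-k(t)\cdot u\big)^2}+\frac12t^2+L,\qquad L=\frac12\big(|p_u|^2+|u|^2\big).
\]
For $h=0$ and $k=0$ this is the flat extension of $L$ in \cite[Theorem 1]{CDR}. In general, for each $t$ the function $1+h-k\cdot u$ solves the Hessian equation $\nabla_i\nabla_jG=0$ of \cite{CDR}, and this keeps the metric flat while the hyperplanes $t=\text{const}$ turn.

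The family depends on $n$ arbitrary functions of one variable. The hypothesis of Theorem \ref{T3} is met by choosing the Taylor coefficients one after another, small and outside countable sets. The resulting $H$ has $2n-1$ independent analytic first integrals and no non-trivial polynomial one. In particular, it does not separate in any orthogonal coordinate system.

\section{Conclusions}

We have found all the analytic potentials in the plane which share with the isotropic oscillator the property that every small orbit has the same least period. Besides the Cartesian sums there are two families of shears, and the polar potentials occupy a single value of the parameter $\kappa$ in one of them. The other family extends the oscillator in any dimension, and it shows that closed orbits do not force a single polynomial first integral beyond the energy.

The results are local near the equilibrium. We have not classified the potentials whose period depends on the energy, as in the Kepler problem, nor those with unequal resonant frequencies, nor the isochronous potentials for $n\ge3$. Lemma \ref{Lshear} holds in all dimensions and may be useful for the last of these problems.

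\end{document}
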